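\documentclass[aps,pra,onecolumn,notitlepage,10pt]{revtex4-1}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Neg}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title{Optimal quantum reservoir processing of entanglement and entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\textbf{A quantum reservoir processor estimates properties of a quantum state by repeating one fixed measurement. We determine how many repetitions are needed for the logarithmic negativity and the von Neumann entropy of an arbitrary $d$-dimensional input. With a readout that gives each repetition a random complex weight, error $\varepsilon$ is reached after $O(d^3/(\varepsilon^2\log^2d))$ repetitions for the logarithmic negativity and $O(d^3/(\varepsilon^2\log^4d))$ for the entropy. Both numbers are asymptotically below the cost of tomography, and we prove that both are optimal among all fixed single-copy measurements (for the negativity, between subsystems of equal size). We also prove that adaptive single-copy measurements need $\Omega(d^3/(\varepsilon\log^5d))$ copies to estimate the entropy or the spectrum. This raises the known lower bound from nearly quadratic to nearly cubic in $d$.}
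\end{abstract}
\maketitle

\section{Introduction}

Reservoir computing leaves the dynamics of a physical network untouched and trains only its readout. Ghosh \textit{et al.}\ applied this principle to quantum inputs~\cite{Ghosh19}. Their quantum reservoir processor (QRP) couples the input to a random lattice and measures the occupation numbers of the sites. In simulations on squeezed-thermal states, linear combinations of the mean occupations reproduced the logarithmic negativity, the entropy and the moments $\Tr\rho^k$. The idea has since been extended to state reconstruction and shadow estimation~\cite{Ghosh20,Li23} and realized with photons~\cite{Suprano24}.

A linear combination of mean occupations is linear in the input~\cite{Innocenti23}, so it can follow a non-linear function only on a restricted family of states. For general states one must either inject several copies at once~\cite{Gili26} or correlate the outcomes of different repetitions. The second route is well developed for moments of fixed order of $\rho$ and of its partial transpose~\cite{HKP20,Elben20,Li26,Liu26}. A fixed number of moments, however, determines neither the entropy nor the negativity.

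Both quantities can be computed from single-copy tomography, which costs $\Theta(d^3/\varepsilon^2)$ copies in dimension $d$~\cite{Chen23}. We know of no better single-copy guarantee for the negativity of a general state. The spectrum is cheaper than tomography~\cite{PTTW25}. Bakshi, Singh and Tan estimate it to constant accuracy from $O(d^3/\log^4d)$ single-copy measurements and conjecture that this is optimal~\cite{BST26}. Converting their guarantee to the entropy by continuity gives $O(d^3/\varepsilon^2)$ again. For collective measurements on all copies the entropy problem is solved, with cost $\Theta(d^2/\log^4d)$ at constant accuracy~\cite{FOW26,Wang26,CGW26}. This nearly quadratic bound is also the best lower bound we know of for single-copy measurements, which leaves a gap of a factor of at least $d$.

Here we close the gap for the setting of a QRP. We give a readout that works for every input state, and we show that no other reservoir or readout operating on single copies improves on it by more than a constant factor. For the entropy and the spectrum at constant accuracy, our lower bound extends to adaptive measurements at the price of one logarithm. Table~\ref{tab} summarizes the results.

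\begin{table}[h]
\caption{\textbf{Copies needed with single-copy measurements.} The earlier entries are the best that we know to follow from stated results. The lower bound of Ref.~\cite{Wang26} is quoted at constant $\varepsilon$.}
\label{tab}
\begin{ruledtabular}
\begin{tabular}{lll}
Task & Earlier & This work\\ \hline
Logarithmic negativity, fixed measurement & $O(d^3/\varepsilon^2)$ & $\Theta\big(d^3/(\varepsilon^2\log^2d)\big)$\\
Entropy, fixed measurement & $O(d^3/\varepsilon^2)$ (allowing adaptivity), $\Omega(d^2/\log^4d)$ & $\Theta\big(d^3/(\varepsilon^2\log^4d)\big)$\\
Entropy or spectrum, adaptive & $\Omega(d^2/\log^4d)$ & $\Omega\big(d^3/(\varepsilon\log^5d)\big)$
\end{tabular}
\end{ruledtabular}
\end{table}

\section{Results}

\subsection{The model}

The input is an unknown state $\rho$ of dimension $d=d_Ad_B$, for instance two optical modes with a cutoff. Our targets are
\begin{equation}
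\Neg(\rho)=\log\|\rho^\Gamma\|_1,\qquad S(\rho)=\Tr h(\rho),\quad h(x)=-x\log x,
\end{equation}
where $\Gamma$ is the partial transpose and logarithms are natural. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. Throughout, $d$ is larger than a constant and $d^{-10}\le\varepsilon\le\varepsilon_0$ for a small constant $\varepsilon_0$.

In each repetition, one copy of $\rho$ enters a reservoir of $L$ two-level sites, the system evolves in a fixed way, and the occupation pattern $y\in\{0,1\}^L$ is recorded. The reservoir is then reset. The pattern has probability $p_y=\Tr(E_y\rho)$ for a POVM $\{E_y\}$. Training supplies output weights, which we arrange as a Hermitian $d\times d$ matrix $W_y$ for each pattern and assume to be known exactly. We call the QRP \emph{stable}, with constant $\kappa$, if for every $\rho$ and every Hermitian $A$
\begin{equation}
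\sum_yp_yW_y=\rho,\qquad \sum_yp_y(\Tr AW_y)^2\le\kappa\|A\|_2^2,\qquad \max_y\|W_y\|_2^2\le\kappa d^2 .
\label{stable}
\end{equation}
Classical shadows have these properties~\cite{HKP20}. The same calculation shows that a frozen random reservoir of logarithmic size has them too (see Supplementary Material).

\begin{proposition}\label{prop}
Load the input into the first sites of an otherwise empty chain of $L=\lceil20\log_2d\rceil$ sites. Let the evolution consist of $CL^2$ Haar-random gates on random neighbouring pairs, drawn once and kept for all repetitions, where $C$ is a large constant. With probability $1-O(1/d)$ there are output weights for which this QRP is stable with $\kappa=25$.
\end{proposition}

The readout is as follows. Draw the number of repetitions $N$ from a Poisson distribution of mean $n$; then $N\le2n$ except with probability $e^{-\Omega(n)}$. For each repetition draw a number $\xi_i=2e^{i\theta_i}$, where $\theta_i$ has density $(1+\cos\theta)/2\pi$, and form the non-Hermitian matrix
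\begin{equation}
R=\frac1n\sum_{i=1}^N\xi_iW_{y_i}.
\end{equation}
The weights satisfy $\Ex\xi=1$ and $\Ex\xi^k=0$ for all $k\ge2$. In $\Ex R^k$, every term that uses a repetition twice therefore vanishes. The expected number of remaining terms is $\Ex[N(N-1)\cdots(N-k+1)]=n^k$, so $\Ex R^k=\rho^k$. Since $\|R\|\le2\sqrt\kappa\,dN/n$ and $N$ has all exponential moments, we may sum Taylor series. For every entire function $f$ of exponential type this gives
\begin{equation}
\Ex\Tr f(R)=\Tr f(\rho),\qquad \Ex\Tr f(R^\Gamma)=\Tr f(\rho^\Gamma).
\label{unbiased}
\end{equation}

Removing bias with complex noise goes back to Stefanski's work on Gaussian data~\cite{Stefanski89}. Estimating a smooth approximation of a non-smooth function without bias is standard in statistics~\cite{LNS99,CaiLow11,Jiao15,WuYang16}, and Chen, Gao and Wang use a single approximation on the whole spectrum for collective measurements~\cite{CGW26}. The task here is to control the fluctuations of Eq.~\eqref{unbiased} for a fixed single-copy measurement.

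\subsection{Recognition and quantification of entanglement}

We approximate $|x|=\frac2\pi\int_0^\infty(1-\cos tx)\,t^{-2}dt$ by removing its high frequencies:
\begin{equation}
f_\Neg(x)=\frac2\pi\int_0^\tau\frac{1-\cos tx}{t^2}\,dt,\qquad 0\le|x|-f_\Neg(x)\le\frac4{\pi\tau}\quad(x\in\mathbb R).
\label{fN}
\end{equation}
In the next two theorems $K=c\log d$, where $c>0$ is a small constant depending only on $\kappa$.

\begin{theorem}\label{thmN}
For a stable QRP take $n=36d^3/(\varepsilon K)^2$ and $\tau=K\sqrt{n/d}$. For every input state, $\log\max\{1,\operatorname{Re}\Tr f_\Neg(R^\Gamma)\}$ is within $\varepsilon$ of $\Neg(\rho)$ with probability $1-O(1/d)$.
\end{theorem}

In particular, comparing the output with $\varepsilon$ distinguishes every separable state from every state with $\Neg(\rho)>2\varepsilon$. The input need not resemble any training state.

\subsection{Entropy estimation and multiprocessing}

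Let $J(w)=\int_0^w(\cos v-1+v^2/2)\,v^{-3}dv$, which is even and entire, and let $\gamma_E$ be Euler's constant. Define the entire function
\begin{equation}
f_S(x)=x\left[2\log\tau+2\gamma_E-3-4J(\tau\sqrt x)\right].
\end{equation}
Two integrations by parts give $\int_w^\infty(1-\cos v)\,v^{-3}dv=\frac34-\frac12\gamma_E-\frac12\log w+J(w)$. Hence, for $x\ge0$,
\begin{equation}
h(x)-f_S(x)=4\int_\tau^\infty\frac{1-\cos t\sqrt x}{t^3}\,dt\ \in\ [0,4/\tau^2].
\label{fS}
\end{equation}

\begin{theorem}\label{thmS}
For a stable QRP take $n=64d^3/(\varepsilon K^2)^2$ and $\tau=K(n/d)^{1/4}$. For every input state, $\operatorname{Re}\Tr f_S(R)$ is within $\varepsilon$ of $S(\rho)$ with probability $1-O(1/d)$.
\end{theorem}

The measurement is the same in both theorems. One record of patterns gives the entropy, the negativity across a cut chosen afterwards, and unbiased estimates $\Tr R^k$ of the purity and all higher moments.

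The different powers of $\log d$ have a simple origin. The readout noise has operator norm of order $\eta=\sqrt{d/n}$, and the derivative of the approximating function may grow by a small power of $d$ within this distance of the spectrum. The kink of $|x|$ lies inside the range of the spectrum of $\rho^\Gamma$, where this allows a resolution $\eta/\log d$. The singularity of $h$ lies at the end of the range of the spectrum of $\rho$, where it allows $\eta/\log^2d$.

\subsection{Limits of any processor}

By a \emph{fixed measurement} we mean that each of $n$ copies is measured with a POVM specified in advance. The POVM may differ between copies and may include randomness drawn independently for each copy. The classical processing is unrestricted. This covers every QRP that is reset between copies, whatever its size, Hamiltonian, dissipation or readout. A protocol \emph{estimates} a quantity if, for every state, its error is at most $\varepsilon$ with probability at least $2/3$.

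\begin{theorem}\label{thmFixed}
Any fixed measurement that estimates $S$ uses $\Omega(d^3/(\varepsilon^2\log^4d))$ copies. For $d_A=d_B$, any fixed measurement that estimates $\Neg$ uses $\Omega(d^3/(\varepsilon^2\log^2d))$ copies.
\end{theorem}

Theorems~\ref{thmN} and~\ref{thmS} are thus optimal in both $d$ and $\varepsilon$, and the negativity is harder than the entropy by a factor $\Theta(\log^2d)$. One could also retune the reservoir in response to earlier outcomes. At constant accuracy this saves at most a factor $O(\log d)$ for the entropy.

\begin{theorem}\label{thmAd}
Any protocol with adaptive, randomized single-copy measurements that estimates $S$ uses $\Omega(d^3/(\varepsilon\log^5d))$ copies. The same holds for estimating the sorted spectrum in total variation distance.
\end{theorem}

As in earlier lower bounds~\cite{LNS99,WuYang16,FOW26,Wang26}, we compare two random inputs with matching moments. Wishart matrices with exactly matched moments were used for collective measurements by Lee and Jo~\cite{LeeJo26}. To gain the additional factor $d$, we join the two ensembles by a path that preserves the moments. Gaussian integration by parts along this path reduces the problem to the operator norm of a sum of single-copy score matrices.

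\section{Discussion}

We have shown that a QRP can estimate the logarithmic negativity and the entropy of any input from one measurement setting, and we have found the optimal number of repetitions. A frozen random reservoir is as good for these tasks, up to a constant factor, as the best fixed measurement one could design. At constant accuracy, Theorem~\ref{thmAd} also establishes the conjecture of Ref.~\cite{BST26} up to a single factor $\log d$. That factor remains open.

The results are asymptotic and we have not optimized constants. Our readout uses joint occupation patterns, whereas Ref.~\cite{Ghosh19} uses mean occupations. We proved stability for a chain of random gates and have not proved it for the dissipative Fermi--Hubbard lattice of that work, although the lower bounds do apply to that lattice. The negativity does not detect entangled states with positive partial transpose. Finally, we leave open its cost under adaptive or collective measurements; see Ref.~\cite{CGW26b} for the related problem of estimating the trace distance.

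\section{Methods}

\textit{Conventions and tools:-}
The letters $c,C$ denote positive constants that may change from line to line. Hermitian $q\times q$ matrices form a real Hilbert space with vectors $|A)$ and inner product $\Tr AB$. For a positive operator $F=\sum_\alpha|A_\alpha)(A_\alpha|$ on this space put $\V(F)=\sum_\alpha A_\alpha^2$. The map $\V$ is linear and order preserving, and $\Tr\V(F)=\Tr F$. A centred random Hermitian matrix $Y$ with covariance $F$ has $\Ex Y^2=\V(F)$. Besides textbook concentration and net bounds~\cite{Vershynin}, we use the following results.

\begin{enumerate}
\item[(T1)] For entire $f$, $\|f(A)\|$ is at most $1+\sqrt2$ times the maximum of $|f|$ on the numerical range of $A$~\cite{CP17}.
\item[(T2)] If $R$ is a sum of Poisson($n$) many independent copies of $\Delta$, then $\operatorname{Var}\varphi(R)\le n\,\Ex|\varphi(R+\Delta)-\varphi(R)|^2$, with $\Delta$ independent of $R$~\cite{LastPenrose}.
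\item[(T3)] A sum $Y$ of independent positive $q\times q$ matrices of norm at most $\ell$ obeys $\Ex e^{\theta\|Y\|}\le q\,e^{2\theta\|\Ex Y\|}$ for $0\le\theta\le1/\ell$~\cite{Tropp12}.
\item[(T4)] A Hermitian $q\times q$ martingale $Y$ starting at zero, with increments of norm at most $\ell$ and predictable quadratic variation at most $vI$, obeys $\Pr(\|Y\|\ge t)\le2q\exp[-t^2/(2v+2\ell t/3)]$~\cite{Tropp11}.
\item[(T5)] Independent centred Hermitian $q\times q$ matrices obey $\Ex\|\sum_jZ_j\|^2\le C\log q\,\|\sum_j\Ex Z_j^2\|+C\log^2q\;\Ex\max_j\|Z_j\|^2$~\cite{Tropp16}.
\item[(T6)] A polynomial $Z$ of degree two in Gaussian variables, with values in a normed space, obeys $(\Ex\|Z\|^p)^{1/p}\le Cp\,(\Ex\|Z\|^2)^{1/2}$ for $p\ge2$~\cite{LT91}.
\item[(T7)] A centred Gaussian Hermitian $q\times q$ matrix $Y$ with covariance $F$ obeys $(\Ex\|Y\|^p)^{1/p}\le C\|\V(F)\|^{1/2}+C\|F\|^{1/2}(\log^{3/2}q+\sqrt p)$. This is the bound of Ref.~\cite{BBvH23} on $\Ex\|Y\|$ combined with Gaussian concentration.
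\end{enumerate}

\textit{Readout noise:-}
Partial transposition is a Hilbert--Schmidt isometry, so Eq.~\eqref{stable} holds for the matrices $W_y^\Gamma$ with mean $\rho^\Gamma$. We treat both cases together. We write $\omega$ for $\rho$ or $\rho^\Gamma$, drop the superscript on $W$ and $R$, and put $\eta=\sqrt{d/n}$. Note that $\|\omega\|\le1$. In both theorems $d^2\log^2d\le n\le d^{24}$ and $\eta\le\varepsilon\log^2d/d$. In this part constants may depend on $\kappa$.

\begin{lemma}\label{noise}
$\Ex\exp(t\|R-\omega\|/\eta)\le e^{Ct}$ for $0\le t\le\log d$.
\end{lemma}

\begin{proof}
By Jensen's inequality it suffices to take $t=\log d$ and to replace $\omega$ by an independent copy $R'$ of $R$. The difference $R-R'$ is distributed as $n^{-1}\sum_{i\le N'}\pm\xi_iW_{y_i}$, with independent uniform signs and $N'\sim\text{Poisson}(2n)$. Let $\lambda=\|\sum_i|W_{y_i})(W_{y_i}|\,\|$. For unit vectors $v,w$ we have $\sum_i|\xi_i\,v^\dagger W_{y_i}w|^2\le4\lambda$. The norm of $R-R'$ is at most twice the maximum of $\operatorname{Re}v^\dagger(R-R')w$ over a net of $9^{4d}$ pairs. Averaging over the signs therefore gives
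\[
\Ex_\pm e^{s\|R-R'\|}\le9^{4d}e^{8s^2\lambda/n^2}.
\]
Put $s=d/\eta$ and apply Jensen's inequality to the power $t/d$. This yields $\Ex_\pm e^{t\|R-R'\|/\eta}\le e^{9t+8t\lambda/n}$. By Eq.~\eqref{stable} and (T3) with $\theta=8t/n\le1/(\kappa d^2)$,
\[
\Ex e^{\theta\lambda}\le d^2\,\Ex e^{2\theta\kappa N'}=d^2\exp[2n(e^{2\theta\kappa}-1)]\le e^{(2+64\kappa)t}.\qedhere
\]
\end{proof}

\textit{Proof of Theorems~\ref{thmN} and~\ref{thmS}:-}
Let $f$ be $f_\Neg$ or $f_S$. We first show that every complex matrix $A$ satisfies
\begin{equation}
\|f'(A)\|\le C\log d\;e^{2K(1+r)},\qquad r=\|A-\omega\|/\eta .
\label{growth}
\end{equation}
By (T1) it is enough to bound $|f'(z)|$ for $z$ within $r\eta$ of the numerical range of $\omega$. Both $|\sin v/v|$ and $|J'(v)|$ are at most $Ce^{|\operatorname{Im}v|}/(1+|v|)$. Their integrals from $0$ to $w$ are thus at most $Ce^{|\operatorname{Im}w|}\log(1+|w|)$.

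For the negativity, $f'(z)=\frac2\pi\int_0^w(\sin v/v)\,dv$ with $w=\tau z$ and $\tau=K/\eta$, so $|\operatorname{Im}w|\le Kr$. For the entropy, $f'(z)=2\log\tau+2\gamma_E-3-4J(w)-2wJ'(w)$ with $w=\tau\sqrt z$ and $\tau=K/\sqrt\eta$. Since $\omega\succeq0$ and $|\operatorname{Im}\sqrt z|^2\le\operatorname{dist}(z,[0,\infty))$, we have $|\operatorname{Im}w|\le K\sqrt r$. In both cases $\log\tau=O(\log d)$ and $|z|\le1+r$, which proves Eq.~\eqref{growth}.

Now let $\Delta=\xi W_y/n$ be the contribution of one further repetition, so that $\|\Delta\|_2\le C\eta^2\le\eta$. Let $Q$ be the maximum of $\|f'(A)\|$ over $\|A-R\|\le\eta$. The Schwarz lemma gives $\|f'(R+s\Delta)-f'(R)\|\le2Q\|\Delta\|/\eta$ for $0\le s\le1$. Hence
\[
\Tr f(R+\Delta)-\Tr f(R)=\int_0^1\Tr[f'(R+s\Delta)\Delta]\,ds=\Tr[f'(R)\Delta]+O(Q\sqrt d\,\eta^3).
\]
Given $R$, the first term has mean square at most $4\kappa dQ^2/n^2$ by Eq.~\eqref{stable}. By (T2), Eq.~\eqref{growth} and Lemma~\ref{noise} with $t=4K$,
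\[
\operatorname{Var}\Tr f(R)\le C\eta^2(1+d^2\eta^2)\,\Ex Q^2\le C\eta^2\log^6d\;e^{CK}.
\]
Choose $c$ so that $4K\le\log d$ and $e^{CK}\le\sqrt d$. The variance is then at most $\varepsilon^2/d$.

By Eqs.~\eqref{unbiased} and~\eqref{fS}, the bias for the entropy is at most $4d/\tau^2=\varepsilon/2$. By Eq.~\eqref{fN}, the bias for $\|\rho^\Gamma\|_1$ is at most $4d/(\pi\tau)<\varepsilon/2$. Chebyshev's inequality completes both proofs, since $\|\rho^\Gamma\|_1\ge1$ and the logarithm is $1$-Lipschitz on $[1,\infty)$.\hfill$\square$

\medskip
\textit{Hard input states:-}
For the lower bounds we redefine $K=2\lceil2\log d\rceil$ and put $m=\lfloor d/4\rfloor$. For the negativity let $B=3K$, $\mathcal I=[-B,B]$ and $b=3$. For the entropy let $B=9K^2$, $\mathcal I=[0,B]$ and $b=3/2$. The next two lemmas are proved in the Supplementary Material.

\begin{lemma}\label{path}
There are constants $c_0,C_0>0$ such that, for each fixed $\delta>0$ and large $d$, there is a Lipschitz path $a(s)\in\mathcal I^M$, $0\le s\le1$, with the following properties.
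\begin{enumerate}
\item[(i)] $\sum_ja_j(s)^k$ is independent of $s$ for $k=1,\dots,K$.
\item[(ii)] $\sum_j(1+|a_j(s)|^b)\le C_0\delta m$ and $\sum_j\int_0^1|a_j'(s)|\,ds\le m^{5/4}$. For the negativity, also $|\sum_ja_j(s)|\le\sqrt m$.
\item[(iii)] $|\sum_j\varphi(a_j(1))-\sum_j\varphi(a_j(0))|\ge c_0\delta m$. Here $\varphi(x)=|x|$ for the negativity, and $\varphi$ is either $h(x)$ or $\sqrt x$ for the entropy.
\end{enumerate}
\end{lemma}

Let $\Pi$ project onto an $m$-dimensional subspace, to be chosen later, and let $g_1,\dots,g_M$ be independent standard complex Gaussian vectors in it. Define
\begin{equation}
X_s=\frac um\sum_ja_j(s)\,g_jg_j^\dagger,\qquad u=\frac{12\varepsilon}{c_0\delta m}.
\end{equation}
By (i), the mean $\bar X=\Ex X_s$ does not depend on $s$. We map a Hermitian matrix $X$ on the subspace to the unit-trace matrix $\tilde\rho(X)=\rho_*+\Lambda(X)$, where
\begin{align}
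\text{entropy:}\quad&\rho_0=\frac{I-\Pi}{d-m},&&\rho_*=(1-\delta um)\rho_0+\delta u\Pi,&&\Lambda(X)=X-(\Tr X)\rho_0;\\
\text{negativity:}\quad&\rho_0=\frac{I+\mathrm{SWAP}^\Gamma}{d+\sqrt d},&&\rho_*=\rho_0,&&\Lambda(X)=X^\Gamma-(\Tr X)\rho_0 .
\end{align}
For the negativity, $\rho_0\succeq I/2d$ and the kernel of $\rho_0^\Gamma$ is the antisymmetric subspace. We require the range of $\Pi$ to lie in this kernel.

We fix a small constant $\delta$ first and then take $\varepsilon_0$ small, so that $ud$ is as small as needed. In both cases $\rho_*\succeq\rho_0/2$, $\rho_*\succeq\delta uI\succeq d^{-12}I$ and $\|\Lambda(X)\|_2\le2\|X\|_2$. We call a probability \emph{negligible} if it is at most $\exp(-d^c)$, uniformly in $s$.

\begin{lemma}\label{sep}
There are numbers $t_s$ with $|t_1-t_0|\ge6\varepsilon$ such that, for each $s$ and except with negligible probability, $\|X_s\|_2\le1$, $\tilde\rho(X_s)\succeq\frac34\rho_*$, and the target ($S$ or $\Neg$) of $\tilde\rho(X_s)$ is within $\varepsilon$ of $t_s$. For the entropy family the same holds with the target $T(\rho)=\sum_i\sqrt{u\max\{\lambda_i(\rho),\delta u\}}$, where $\lambda_i(\rho)$ are the eigenvalues.
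\end{lemma}

\textit{Integration by parts:-}
Let $\{e_\alpha\}$ be an orthonormal basis of the Hermitian $m\times m$ matrices, and let $D=\sum_\alpha e_\alpha\partial_\alpha$. For a scalar function $\Psi$, the expression $D^k\Psi=\sum e_{\alpha_1}\cdots e_{\alpha_k}\partial_{\alpha_1}\cdots\partial_{\alpha_k}\Psi$ is an $m\times m$ matrix.

\begin{lemma}\label{ibp}
For smooth, compactly supported $\Psi$,
\[
|\Ex\Psi(X_1)-\Ex\Psi(X_0)|\le m^{5/4}\left(\frac{uB}m\right)^{K+1}\sup_{s,j}\Ex\left[|g_j|^2\,\|D^{K+1}\Psi(X_s)\|\right].
\]
\end{lemma}

\begin{proof}
Write $\beta_j=ua_j/m$. For almost every $s$ we have $\frac d{ds}\Ex\Psi(X_s)=\sum_j\beta_j'\,\Ex[g_j^\dagger(D\Psi)g_j]$. A standard complex Gaussian variable $z$ obeys $\Ex[\bar z\varphi]=\Ex[\partial\varphi/\partial z]$. Applying this to the components of $g_j$ gives
\[
\Ex[g_j^\dagger(D^k\Psi)g_j]=\Ex\Tr D^k\Psi+\beta_j\,\Ex[g_j^\dagger(D^{k+1}\Psi)g_j].
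\]
After $K$ iterations,
\[
\frac d{ds}\Ex\Psi(X_s)=\sum_{k=1}^K\Big(\sum_j\beta_j'\beta_j^{k-1}\Big)\Ex\Tr D^k\Psi+\sum_j\beta_j'\beta_j^K\,\Ex[g_j^\dagger(D^{K+1}\Psi)g_j].
\]
The first sum vanishes by (i). Integrating the second over $s$ and using (ii) proves the claim.
\end{proof}

\textit{Reduction to a score bound:-}
Consider a protocol that estimates the target from $n$ copies. We may assume $n\le d^{24}$, since otherwise the theorems hold. We feed it the input
\begin{equation}
\rho(X)=\tilde\rho(X)-P\Lambda(X-\bar X).
\end{equation}
Here $P$ is an orthogonal projection on the space of traceless Hermitian matrices, which will be chosen so that
\begin{equation}
\|P\Lambda(X_s-\bar X)\|\le ud^{-1/5}\quad\text{except with negligible probability.}
\label{smallP}
\end{equation}
A correction of this size moves each eigenvalue by at most $ud^{-1/5}$, so it changes $S$ by $O(ud^{4/5}\log d)=o(\varepsilon)$. It changes $\Neg$ by $o(\varepsilon)$ as well, because $\|Z^\Gamma\|_1\le\sqrt d\,\|Z\|_2\le d\|Z\|$. By Lemma~\ref{sep}, except with negligible probability $X_s$ lies in
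\[
\mathcal G=\{X:\|X\|_2\le1,\ \rho(X)\succeq\tfrac23\rho_*\}.
\]

Let $A$ be the indicator that the output exceeds $(t_0+t_1)/2$, and let $\Phi(X)$ be its mean on the input $\rho(X)$. If repetition $i$ returns an outcome with effect $E$, define its score matrix by
\begin{equation}
\zeta_i=\frac{\Lambda^\dagger(1-P)E^\circ}{\Tr E\rho(X)},\qquad E^\circ=E-\frac{\Tr E}dI .
\end{equation}
Each score has mean zero given the past. Replacing $X$ by $X+H$ multiplies the probability of a record by $\prod_i(1+\Tr\zeta_iH)$, whether or not the measurements are adaptive. Therefore
\begin{equation}
D^k\Phi(X)=\Ex[A\,U_k],\qquad U_k=\sum_{i_1,\dots,i_k\ \text{distinct}}\zeta_{i_1}\cdots\zeta_{i_k}.
\label{U}
\end{equation}
We claim that
\begin{equation}
\Ex\|U_{K+1}\|\le\sqrt m\,\sigma^{K+1}\ \text{ for all }X\in\mathcal G\qquad\Longrightarrow\qquad\sigma\ge\frac{m}{e\,uB}\ge\frac{c\,d^2}{\varepsilon B}.
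\label{criterion}
\end{equation}

To see this, note that $\rho(X)\succeq\rho_*/2$ within Hilbert--Schmidt distance $d^{-20}$ of $\mathcal G$. There $\|\zeta_i\|_2\le4/(\delta u)$, so the partial derivatives of $\Phi$ of order $k$ are at most $d^{Ck}$. Take a smooth cutoff $0\le\chi\le1$ that is supported in this neighbourhood and equals one near $\mathcal G$, with partial derivatives of order $k\le K+1$ at most $d^{Ck}$. Such a cutoff is obtained by convolving an indicator with $K+1$ bump functions of width $d^{-30}$. Then $\Psi=\chi\Phi$ satisfies $\|D^{K+1}\Psi\|\le d^{CK}=e^{O(\log^2d)}$ everywhere. The negligible event $X_s\notin\mathcal G$ thus contributes $o(1)$ in Lemma~\ref{ibp}, and
\[
|\Ex\Psi(X_1)-\Ex\Psi(X_0)|\le m^{11/4}(\sigma uB/m)^{K+1}+o(1).
\]
The protocol has error at most $\varepsilon$ with probability $2/3$, so by Lemma~\ref{sep} the left side is at least $1/3-o(1)$. Since $K\ge4\log d$, the right side would be $o(1)$ if $\sigma uB/m\le1/e$. This proves Eq.~\eqref{criterion}.

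We record one more estimate. Let $E^\sharp$ be $E$ for the entropy and $E^\Gamma$ for the negativity. Then $\Lambda^\dagger E^\circ=\Lambda^\dagger E=\Pi E^\sharp\Pi-(\Tr E\rho_0)\Pi$, so
\begin{equation}
(\Lambda^\dagger E)^2\preceq2\Pi(E^\sharp)^2\Pi+2(\Tr E\rho_0)^2\Pi .
\label{square}
\end{equation}

\textit{Proof of Theorem~\ref{thmAd}:-}
Use the entropy family with any $\Pi$ and with $P=0$. Any random choices of the protocol are included in the record. On $\mathcal G$ we have $\Tr E\rho(X)\ge\frac12\delta u\Tr E$ and $\Tr E\rho(X)\ge\frac14\Tr E\rho_0$. Together with Eq.~\eqref{square} and $E^2\preceq(\Tr E)E$, this gives, for any POVM,
\[
\Ex[\zeta_i^2\mid\text{past}]\preceq(C/u)\Pi,\qquad\|\zeta_i\|\le C/u .
\]
The complex weights of the readout now serve a second purpose: $U_k=\Ex_\xi(\sum_i\xi_i\zeta_i)^k$. For fixed $\xi$, the Hermitian and anti-Hermitian parts of $\sum_i\xi_i\zeta_i$ are martingales. Integrating the tail (T4) for $k=K+1\ge\log m$ gives
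\[
(\Ex\|U_k\|)^{1/k}\le C\big(\sqrt{nk/u}+k/u\big).
\]
The term $k/u=O(d\log d/\varepsilon)$ is much smaller than $d^2/(\varepsilon B)$. Eq.~\eqref{criterion} therefore requires $nd\log d/\varepsilon\ge c\,d^4/(\varepsilon^2\log^4d)$, which is the claimed bound for $S$.

The same argument applies to $T$. This function is Lipschitz in the $\ell_1$ distance between spectra, with constant $1/(2\sqrt\delta)$. An estimate of the spectrum thus gives one of $T$ with a constant factor more error, which proves the second statement.\hfill$\square$

\medskip
\textit{Proof of Theorem~\ref{thmFixed}:-}
Let $E$ run over the non-zero effects of all $n$ POVMs, so that $\sum_EE=nI$. Put $p_E=\Tr E\rho_*$ and
\[
G=\sum_E\frac{(\Tr E)E}{p_E},\qquad F=\sum_E\frac{|E^\circ)(E^\circ|}{p_E}.
\]
The operator $F$ is the Fisher information at $\rho_*$. Since the measurement is known in advance, we may choose $\Pi$ and $P$ to suit it.

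\emph{Step 1: the subspace.} We choose $\Pi$ so that
\begin{equation}
\|G\|\le Cnd,\qquad\Big\|\sum_E\Pi(E^\sharp)^2\Pi/p_E\Big\|\le Cnd .
\label{choice}
\end{equation}
For the entropy, the second bound follows from the first. Take $\Pi$ Haar-random. By concentration of measure, a given effect has $\Tr E\Pi\le\frac12\Tr E$ except with probability $e^{-cd}$. Effects with this property have $p_E\ge\Tr E/4d$ and contribute at most $4ndI$ to $G$. The others have $p_E\ge\delta u\Tr E$, so their contribution has expected trace at most $nd\,e^{-cd}/(\delta u)\le nd$. A suitable $\Pi$ therefore exists.

For the negativity, $p_E\ge\Tr E/2d$ gives $\|G\|\le2nd$. The matrix $\sum_E(E^\Gamma)^2/p_E$ has trace at most $\Tr G\le2nd^2$. Compress it to the antisymmetric subspace, whose dimension is at least $3d/8$, and let $\Pi$ project onto the $m$ lowest eigenvectors. Their eigenvalues are at most $2nd^2/(d/8)=16nd$.

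Now $(E^\circ)^2\preceq2(\Tr E)E+2(\Tr E)^2I/d^2$ and $\sum_E(\Tr E\rho_0)^2/p_E\le2n$. Eqs.~\eqref{square} and~\eqref{choice} therefore imply
\begin{equation}
\|\V(F)\|\le Cnd,\qquad\|\V(\Lambda^\dagger F\Lambda)\|\le Cnd .
\label{VF}
\end{equation}

\emph{Step 2: removing the best-measured directions.} Let $P$ be the spectral projection of $F$ onto eigenvalues above $n\sqrt d$. Then $P\preceq F/(n\sqrt d)$, so $\|\V(P)\|\le C\sqrt d$ and $\Tr P\le Cd^{3/2}$. Write
\[
P\Lambda(X_s-\bar X)=\sum_jZ_j,\qquad Z_j=\frac{ua_j}mP\Lambda(g_jg_j^\dagger-\Pi).
\]
The covariance of $g_jg_j^\dagger$ is the identity, so that of $Z_j$ is at most $4(uB/m)^2P$. There are $M\le m$ terms. Hence $\|\sum_j\Ex Z_j^2\|$ and each $\Ex\|Z_j\|_2^2$ are at most $Cu^2B^2d^{-1/2}$. By (T6) with $p=\log d$, the maximum over $j$ costs a further factor $C\log^2d$. Then (T5) gives $\Ex\|\sum_jZ_j\|^2\le Cu^2B^2d^{-1/2}\log^4d$. Markov's inequality and (T6) with $p=d^{1/30}$ now prove Eq.~\eqref{smallP}.

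\emph{Step 3: the scores.} Fix $X\in\mathcal G$ and $k=K+1$. The scores are independent and centred, and their covariances $F_i$ satisfy
\[
\sum_iF_i\preceq\bar F:=2\Lambda^\dagger(1-P)F(1-P)\Lambda\preceq2\Lambda^\dagger F\Lambda .
\]
Thus $\|\bar F\|\le8n\sqrt d$, and $\|\V(\bar F)\|\le Cnd$ by Eq.~\eqref{VF}. A matrix entry of $U_k$ equals $\sum_{\text{distinct}}\langle\Theta,\zeta_{i_1}\otimes\cdots\otimes\zeta_{i_k}\rangle$, where $\Theta$ is the symmetric tensor for which $\langle\Theta,Z^{\otimes k}\rangle$ is that entry of $Z^k$. Terms with different sets of indices are uncorrelated. The mean square of the entry is therefore
\[
k!\sum_{\text{distinct}}\langle\Theta,(F_{i_1}\otimes\cdots\otimes F_{i_k})\Theta\rangle\le k!\,\langle\Theta,\bar F^{\otimes k}\Theta\rangle=\Ex|\langle\Theta,Z^{\otimes k}\rangle|^2 .
\]
The last step is Wick's formula for $Z=(Y+iY')/\sqrt2$, where $Y,Y'$ are independent centred Gaussian Hermitian matrices with covariance $\bar F$. Summing over entries and applying (T7),
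\[
\Ex\|U_k\|_2^2\le\Ex\|Z^k\|_2^2\le m\,2^k\,\Ex\|Y\|^{2k}\le m\,(Cnd)^k .
\]
Eq.~\eqref{criterion} applies with $\sigma^2=Cnd$ and gives $n\ge c\,d^3/(\varepsilon B)^2$. Inserting $B=9K^2$ and $B=3K$ proves the two statements.\hfill$\square$

\newpage
\section{Supplementary material}

\textbf{The moment-preserving path (Lemma~\ref{path}):-}
We first construct a signed measure that annihilates polynomials of degree $K$. For integers $|l|<4K$ put
\[
\theta_l=\frac{\pi l}{8K},\qquad\nu_l=(-1)^l\left(\frac{\sin K\theta_l}{K\sin\theta_l}\right)^6,\qquad z_l=\frac{8K}\pi\sin\theta_l ,
\]
with $\nu_0=1$. The nodes are $x_l=z_l$ for the negativity and $x_l=z_l^2$ for the entropy. They lie in $\mathcal I$.

Since $K$ is even, the term $l=4K$ would vanish, so sums over $l$ cover a full period of length $8K$. For $0\le k\le K$, the product $(-1)^l\nu_lz_l^{2k}$ is a trigonometric polynomial in $2\theta_l$ of degree less than $4K$, so its alternating sum is zero. Odd powers of $z_l$ cancel by symmetry. In both cases, therefore,
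\begin{equation}
\sum_l\nu_lx_l^k=0\qquad(0\le k\le K).
\label{annih}
\end{equation}
Also $|\nu_l|\le\min\{1,(4/|l|)^6\}$ and $|z_l|\le|l|$, so $\sum_l|\nu_l|(1+|x_l|^b)\le C$.

As $K\to\infty$ we have $z_l\to l$ and $\nu_l\to\nu_l^\infty=(-1)^l[\sin(\pi l/8)/(\pi l/8)]^6$. The Fourier transform of $[\sin(\pi x/8)/(\pi x/8)]^6$ is non-negative and supported in $[-3\pi/4,3\pi/4]$. By Poisson summation, $\psi(t)=\sum_l\nu_l^\infty\cos tl$ is non-negative and vanishes for $|t|\le\pi/4$. Its mean is $\nu_0^\infty=1$. In particular $\sum_l\nu_l^\infty=\sum_l\nu_l^\infty l^2=0$. The integral formula for $|x|$, and Eq.~\eqref{fS} in the limit $\tau\to0$, now give
\[
\sum_l\nu_l^\infty|l|=-\frac2\pi\int_0^\infty\frac{\psi(t)}{t^2}dt<0,\qquad\sum_l\nu_l^\infty h(l^2)=-4\int_0^\infty\frac{\psi(t)}{t^3}dt<0 .
\]
By dominated convergence there is $c_0>0$ such that $|\sum_l\nu_l\varphi(x_l)|\ge2c_0$ for large $K$ and each function $\varphi$ in (iii).

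Next we turn the measure into points. Give node $l$ the real multiplicity $w_l(s)=\delta m[(1-s)\nu_l^++s\nu_l^-]$, where $\nu_l^\pm$ are the positive and negative parts of $\nu_l$. Represent it by the points
\[
x_l\min\{1,\max\{0,w_l(s)-i\}\},\qquad i=0,\dots,\lceil\delta m|\nu_l|\rceil-1 .
\]
These are $\lfloor w_l\rfloor$ copies of $x_l$, at most one point between $0$ and $x_l$, and zeros. Each point moves monotonically in $s$. Let $T_k$ be the Chebyshev polynomial rescaled to $\mathcal I$, so that $|T_k|\le1$ there. The sum of $T_k(a)-T_k(0)$ over the points equals $\sum_lw_l(s)[T_k(x_l)-T_k(0)]+O(K)$. For $k\le K$ the main term is independent of $s$ by Eq.~\eqref{annih}. The change $r_k(s)$ of this sum between $0$ and $s$ is therefore $O(K)$.

We cancel this error exactly with a few more points. Add $K^5$ copies of each of $K$ points whose rescaled coordinates are $\cos\phi_1,\dots,\cos\phi_K$. Consider the map $\Xi(\phi)=(\sum_i\cos k\phi_i)_{k=1}^K$. At $\phi_i^0=\pi i/(K+1)$ its Jacobian $-k\sin k\phi^0_i$ is $-\operatorname{diag}(k)$ times the discrete sine transform, so all singular values are at least one. The Jacobian is $K^{5/2}$-Lipschitz. By the inverse function theorem, $\Xi$ has a $2$-Lipschitz inverse on the ball of radius $K^{-5/2}/4$ about $\Xi(\phi^0)$. Since $|r(s)|/K^5=O(K^{-7/2})$, we may define $\phi(s)$ by $\Xi(\phi(s))=\Xi(\phi^0)-r(s)/K^5$. This gives (i).

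The $K^6$ added points and the $O(K)$ points affected by rounding change the sums in (ii) and (iii) by $K^{O(1)}=o(\sqrt m)$. For the negativity the original points cancel in pairs in $\sum_ja_j$. Their total variation is $O(Bm)$, and that of the added points is at most $mK^{O(1)}$, because $|T_k'|\le k^2$ in rescaled coordinates. This proves (ii) and (iii).\hfill$\square$

\medskip
\textbf{Separation and positivity (Lemma~\ref{sep}):-}
There are $M\le C_0\delta m$ Gaussian vectors. Except with negligible probability, their Gram matrix divided by $m$ has its spectrum within $C\sqrt\delta$ of one. Here and in the error bounds that display $\sqrt\delta$, the constant $C$ does not depend on $\delta$. Ostrowski's theorem~\cite{HJ} states that congruence by a matrix $V$ multiplies each ordered eigenvalue of a Hermitian matrix by a number between the extreme eigenvalues of $VV^\dagger$. The eigenvalues of $X_s$ are therefore $u\vartheta_ja_j$ with $|\vartheta_j-1|\le C\sqrt\delta$, together with $m-M$ zeros. In particular $\|X_s\|_2\le\|X_s\|_1=O(\varepsilon)$. Bernstein's inequality gives $|\Tr(X_s-\bar X)|\le u\sqrt m$, again except with negligible probability.

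\emph{Entropy.} Here $X_s\succeq0$, and $\mu=\Tr X_s+\delta um=O(\varepsilon)$. Hence $\tilde\rho(X_s)\succeq\frac34\rho_*$, and
\[
S(\tilde\rho)=u\sum_j[h(\vartheta_ja_j+\delta)-h(\delta)]+um\,h(\delta)-\mu\log u+h(1-\mu)+(1-\mu)\log(d-m).
\]
The terms after the sum are within $O(u\sqrt m\log d)=o(\varepsilon)$ of a constant independent of $s$. Each summand obeys
\[
|h(\vartheta a+\delta)-h(\delta)-h(a)|\le C\sqrt\delta\,(1+a^{3/2}).
\]
By (ii), the total error is at most $C\sqrt\delta\,C_0\delta um=12C\sqrt\delta\,(C_0/c_0)\varepsilon$, which is below $\varepsilon/2$ for small $\delta$. We may thus take $t_s=u\sum_jh(a_j(s))+\text{const}$, and (iii) gives $|t_1-t_0|\ge12\varepsilon$. In the same way,
\[
T(\tilde\rho)=u\sum_j\big[\sqrt{\vartheta_ja_j+\delta}-\sqrt\delta\big]+um\sqrt\delta+\sqrt{u(d-m)(1-\mu)}
\]
is within $\varepsilon$ of $u\sum_j\sqrt{a_j(s)}+\text{const}$.

\emph{Negativity.} The matrices $\rho_0^\Gamma\succeq0$ and $X_s$ have orthogonal supports, so $\|\tilde\rho^\Gamma\|_1=1-\Tr X_s+\|X_s\|_1$. Moreover $|\Tr X_s|\le2u\sqrt m=o(\varepsilon)$. For small $\delta$, the target is thus within $\varepsilon$ of $t_s=\log(1+u\sum_j|a_j(s)|)$. The argument of this logarithm lies in $[1,2]$, so (iii) gives $|t_1-t_0|\ge6\varepsilon$.

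Since $\rho_0\succeq I/2d$ and $ud$ is small, the bound $\tilde\rho\succeq\frac34\rho_0$ follows once we show $\|X_s^\Gamma\|\le Cu$. By (ii), $\|\bar X^\Gamma\|\le\|\bar X\|_2\le u$. It remains to bound $Y^\Gamma$, where $Y=X_s-\bar X$. As $\sum_ja_j^2\le m$, Bernstein's inequality gives, for any matrix $A$ with $\|A\|_2\le1$,
\begin{equation}
\Pr(|\Tr AY|>ut)\le4\exp\left[-cm\min\left\{t^2,\frac t{B\|A\|}\right\}\right].
\label{bern}
\end{equation}

Let $r=\lceil d^{1/8}\rceil$. Apply Eq.~\eqref{bern} with $t=1/r$ to the matrix elements of $Y^\Gamma$ between unit product vectors. The exponent is at least $cd^{3/4}$, while $1/8$-nets of the four local vectors have $e^{O(\sqrt d)}$ elements in total. Except with negligible probability, all these matrix elements are therefore at most $2u/r$. It follows that $|v^\dagger Y^\Gamma v|\le2u$ whenever $|v|\le1$ and $v$ has Schmidt rank at most $r$.

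Now let $w$ belong to a $1/4$-net of the unit sphere of $\mathbb C^d$, of size at most $9^{2d}$. Let $v$ consist of its $r$ leading Schmidt terms, so that the Schmidt coefficients of $w-v$ are at most $r^{-1/2}$. For any vectors $x,y$, the norm $\|(xy^\dagger)^\Gamma\|$ is the product of their largest Schmidt coefficients. Hence $A=(ww^\dagger-vv^\dagger)^\Gamma$ has $\|A\|\le3r^{-1/2}$ and $\|A\|_2\le1$. Since $B\|A\|\to0$, Eq.~\eqref{bern} with a large constant $t$ survives the union bound over the net. Thus $|w^\dagger Y^\Gamma w|\le(t+2)u$ on the net, and $\|Y^\Gamma\|\le2(t+2)u$.\hfill$\square$

\medskip
\textbf{Stability of a random reservoir (Proposition~\ref{prop}):-}
Let $V$ be the isometry from the input to the final state of the chain. Put $v_y=2^{L/2}V^\dagger|y\rangle$, so that $E_y=2^{-L}v_yv_y^\dagger$. Random local circuits with $O(L^2)$ gates reproduce all Haar moments of degree at most $42$ in the unitary and in its conjugate to within $2^{-100L}$~\cite{BHH16}. This error is too small to affect the estimates below, so we compute with the Haar measure.

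Multiplying $|v_y|^2$ by an independent variable of mean one gives the squared norm of a standard Gaussian vector in $\mathbb C^d$. By Jensen's inequality, $\Ex(|v_y|^2-d)^{42}=O(d^{21})$. Markov's inequality and a union bound over the $2^L\le2d^{20}$ patterns give $\max_y|v_y|^2\le2d$ with probability $1-O(1/d)$.

Joint moments of bounded order of the components of the $v_y$ equal those of independent standard Gaussians up to $O(2^{-L})$~\cite{CS06}. Let $M_k=2^{-L}\sum_y(v_yv_y^\dagger)^{\otimes k}$, and let $\Sigma_k$ be the sum of the $k!$ operators that permute the tensor factors. For $k=2,3$ it follows that $\Ex\|M_k-\Sigma_k\|_2^2=O(d^62^{-L})$. Hence $\|M_k-\Sigma_k\|_2\le d^{-6}$ with probability $1-O(d^{-2})$.

On these events the self-adjoint map $\mathcal M(A)=\sum_y(\Tr E_yA)\,v_yv_y^\dagger$ is within $d^{-6}$ of $A\mapsto A+(\Tr A)I$. So $A'=\mathcal M^{-1}(A)$ satisfies $\|A'\|_2\le2\|A\|_2$ and $|\Tr A'|\le\|A\|_2$. Set $W_y=\mathcal M^{-1}(v_yv_y^\dagger)$. Then $\sum_yp_yW_y=\rho$ and $\|W_y\|_2\le4d$. Finally,
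\[
\sum_yp_y(\Tr AW_y)^2=\Tr[M_3(\rho\otimes A'\otimes A')]\le25\|A\|_2^2 ,
\]
because each of the six permutations contributes at most $4\|A\|_2^2$ and the remainder at most $4d^{-6}\|A\|_2^2$.\hfill$\square$

\end{document}
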